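\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\renewcommand{\S}{\mathbf{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\E}{\mathbf{E}}

\title{On semidefinite approximations of hyperbolicity cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_p$ be the cross-section of the hyperbolicity cone of a hyperbolic polynomial $p$. We show that semidefinite programs cannot efficiently simulate hyperbolic programs, even approximately. First, there are absolute constants $\epsilon,c>0$ and hyperbolic polynomials $p$ of degree six in $d+1$ variables such that every convex set between $K_p$ and $(1+\epsilon)K_p$ has semidefinite extension complexity at least $\exp(cd/\log^5 d)$. This is optimal up to the logarithmic factor. Second, for every constant $R$ there are convex bodies in $\RR^d$, described by hyperbolic programs of polynomial size, whose semidefinite approximations within a factor $R$ have size $\exp(d^{\Omega(1)})$. Both bounds come from a random polynomial map that is Lipschitz but has no small semidefinite certificate of being so.
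\end{abstract}

\section{Introduction}

A homogeneous polynomial $p(t,z)$ on $\RR\times\RR^d$ is \emph{hyperbolic} if $p(1,0)\neq0$ and $t\mapsto p(t,z)$ has only real roots for every $z$. G\r{a}rding \cite{Gar} proved that the largest root $\lambda_{\max}(z)$ is a convex function of $z$. The \emph{hyperbolicity cone} of $p$ and its cross-section are
\[
\Lambda_p=\{(t,z): t\ge\lambda_{\max}(z)\},\qquad K_p=\{z:\lambda_{\max}(z)\le1\}.
\]
Linear optimization over affine sections of such cones is called hyperbolic programming. It contains semidefinite programming, where $p$ is a determinant, and it can be solved by interior-point methods with the barrier $-\log p$ \cite{Gul,Ren}.

Linear, second-order cone, semidefinite and hyperbolic programming form an increasing chain, and at each step one can ask whether something is really gained. Ben-Tal and Nemirovski \cite{BTN} approximated the second-order cone by small linear programs. Fawzi \cite{Faw} proved that nothing similar is possible for the cone $\S^n_+$ of positive semidefinite matrices. This paper is about the last step: can hyperbolicity cones be approximated by small semidefinite programs? Size is measured as follows.

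\begin{definition}
The \emph{semidefinite extension complexity} of a convex set $L$ is the least $r$ for which $L$ is a linear image of an affine section of $\S^r_+$.
\end{definition}

The answer is negative, already for polynomials of constant degree.

\begin{theorem}\label{thm:main}
There are absolute constants $\epsilon,c>0$ with the following property. For every large $d$ there is a hyperbolic polynomial $p$ of degree six on $\RR\times\RR^d$ such that $K_p$ is a centrally symmetric convex body, and every convex set $L$ with $K_p\subset L\subset(1+\epsilon)K_p$ has semidefinite extension complexity at least $\exp(cd/\log^5d)$.
\end{theorem}

The bodies in Theorem \ref{thm:main} are close to Euclidean balls, so $\epsilon$ has to be small. With several cones, any constant factor can be ruled out.

\begin{theorem}\label{thm:amp}
For every $R>1$ there is $c>0$ such that, for infinitely many $d$, some centrally symmetric convex body $K\subset\RR^d$ has the following two properties.
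\begin{enumerate}
\item[(i)] $K$ is a linear image of an affine section of a product of hyperbolicity cones of degree at most six, with $O(d)$ variables in total.
\item[(ii)] Every convex set $L$ with $K\subset L\subset RK$ has semidefinite extension complexity at least $\exp(d^c)$.
\end{enumerate}
\end{theorem}

Some remarks on these statements and on earlier work are in order.
\begin{itemize}
\item Every symmetric convex body in $\RR^d$ is within a factor $1+\epsilon$ of a polytope with $(O(1/\epsilon))^d$ facets. Theorem \ref{thm:main} is therefore tight up to the factor $\log^5d$: for these cones, semidefinite lifts do hardly better than listing linear inequalities. Hyperbolic quadratics give second-order cones. We do not know what happens in degrees three, four and five.

\item The polynomial $p$ has $O(d^6)$ coefficients and its barrier has parameter six, so it is easy to optimize over $K_p$. Our construction is random and succeeds with high probability (Remark \ref{rem:whp}). We do not have a deterministic one.

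\item The closest earlier lower bound is due to Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW}. They showed by counting that some hyperbolicity cones of degree $k$ in $d$ variables are not sections of a semidefinite cone of size less than $(d/k)^{\Omega(k)}$, even when a very small error is allowed. That bound is polynomial in the number of coefficients of $p$. Oliveira \cite{Oli} obtained superpolynomial bounds for explicit cones under the hypothesis $\mathrm{VP}\ne\mathrm{VNP}$, also for sections. Our bounds are unconditional, they allow projections and a constant error, and they are exponential in a power of the description length of $p$. We know of no earlier superpolynomial bound of this kind.

\item The generalized Lax conjecture and its variant with projections concern the \emph{existence} of exact semidefinite descriptions. That is a different matter. A set with no exact description can have very small approximations, as the exponential cone does \cite{FSP}. In the other direction, the cones of Theorem \ref{thm:main} have smooth boundary, so they do have exact semidefinite lifts by a theorem of Netzer and Sanyal \cite{NS}.

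\item Theorem \ref{thm:main} also holds for the sublevel set $\{f\le1\}$ of a convex form $f$ of degree six (Remark \ref{rem:convex}). Sublevel sets of sos-convex forms of fixed degree have lifts of polynomial size \cite{HN}. It was known that convex polynomials need not be sos-convex \cite{AP}. Our result shows that no other small semidefinite formulation can replace the sum-of-squares one.

\item Strong lower bounds on semidefinite extension complexity are known for polytopes of NP-hard problems \cite{LRS,KL} and for the perfect matching polytope \cite{OAI}. Matching is tractable, but for every fixed $\epsilon$ the matching polytope has a linear $(1+\epsilon)$-approximation of polynomial size. The bodies of Theorems \ref{thm:main} and \ref{thm:amp} are tractable and remain hard at constant accuracy.
\end{itemize}

\paragraph{Organization} Section \ref{sec:bg} contains background on the noise operator and on slack matrices. Theorems \ref{thm:main} and \ref{thm:amp} are proved in Sections \ref{sec:main} and \ref{sec:amp}. The convexity of our bodies depends on the Lipschitz property of a random quintic map $\varphi$. We construct a second distribution under which $\varphi$ takes unrelated values at two nearby points $x$ and $y$, and which looks like the original one to low-degree polynomials if only one of the points is revealed. This use of a planted distribution follows the pseudo-calibration method \cite{BHK,HKP}, which Brown-Cohen and Raghavendra \cite{BCR} applied to linear extended formulations. The new difficulty is that the lift may be tailored to $\varphi$. To deal with it we apply, twice, a version of a decomposition of Kothari and Lin \cite{KL}. That version is proved in Section \ref{sec:noise}.

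\section{Background}\label{sec:bg}

Throughout, $|\cdot|$ is the Euclidean norm of a vector or tensor and the Frobenius norm of a matrix.

\subsection{Noise and sums of squares}

We use two probability spaces: the hypercube $\{-1,1\}^N$ with the uniform measure, and $\RR^N$ with the standard Gaussian measure. On either one, $\|A\|_q=(\E|A|^q)^{1/q}$. The noise operator $T_\rho$ averages a function over a $\rho$-correlated copy of its argument. It multiplies the Fourier or Hermite component of degree $j$ by $\rho^j$. Operators act on matrix-valued functions entry by entry.

A \emph{$D$-square} is a function $P^TP$, where $P$ is a matrix with any number of rows whose entries are polynomials of degree at most $D$. A scalar $D$-square is a sum of squares of such polynomials. The next lemma says that noise turns a positive semidefinite function into a $D$-square, up to a very small error.

\begin{lemma}\label{lem:noise}
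For every $0<\rho<1$ there are $c,D_0>0$ such that the following holds for all $D\ge D_0$ and all $N,r$. Put $\epsilon_D=\exp(-cD/\log^2D)$.
\begin{enumerate}
\item[(a)] For every $A:\{-1,1\}^N\to\S^r_+$ there is a $D$-square $\Sigma$ with $\|T_\rho A-\Sigma\|_4\le\sqrt r\,\epsilon_D\|A\|_8$.
\item[(b)] On Gaussian space there is a linear contraction $\mathcal R$ of $L^2$ that takes values in the polynomials of degree at most $D$ and agrees with $T_\rho$ on those of degree at most $cD$. For every $A:\RR^N\to\S^r_+$ in $L^8$ there is a $D$-square $\Sigma$ with $\|\mathcal RA-\Sigma\|_4\le\sqrt r\,\epsilon_D\|A\|_8$.
\end{enumerate}
\end{lemma}

Kothari and Lin \cite[Lemma 3.3]{KL} factor $T_\rho A$ on the hypercube with a bound on the Fourier moments of the factor. We need the Gaussian case too, as well as polynomial approximation in $L^4$, so we give a complete proof.

\subsection{Slack matrices, positive semidefinite rank}

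A \emph{psd factorization of size $r$} of a finite matrix $M$ is an expression $M(x,y)=\Tr(A(y)B(x))$ with $A(y),B(x)\in\S^r_+$. We use the easy direction of the factorization theorem \cite{GPT,FGPRT}, in the following form.

\begin{lemma}\label{lem:slack}
Let $K$ be the unit ball of a norm $N$, with dual norm $N^*$. Suppose that $K\subset L\subset RK$, where $L$ has semidefinite extension complexity $r$. Let $(z_x)$ and $(g_y)$ be finite families of nonzero vectors with $R\,N(z_x)N^*(g_y)\le\lambda$ for all $x,y$. Then the matrix $\lambda-\la g_y,z_x\ra$ has a psd factorization of size $r+1$.
\end{lemma}

Indeed, if $\alpha=\max_xN(z_x)$, the points $z_x/\alpha$ lie in $L$ and the inequalities $\la\alpha g_y,\cdot\ra\le\lambda$ are valid on $L$.

We also need a standard normalization, which goes back to \cite{BDP}: a psd factorization of size $r$ can be chosen so that
\begin{equation}\label{eq:normal}
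\Tr B(x)\le r,\qquad \Tr A(y)\le\max M .
\end{equation}
To see this, restrict to the span of the ranges of the $B(x)$, and take a convex combination of the $B(x)$ with the largest determinant. After a change of basis this combination is the identity. First-order optimality gives $\Tr B(x)\le r$, and $\Tr A(y)$ is a convex combination of entries of $M$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\paragraph{The polynomial} Let $\gamma>0$ be a small absolute constant, let $\mu$ be a large integer depending on $\gamma$, and put $m=\mu n$. Let $G=(G_1,\dots,G_m)$, where the $G_j\in(\RR^n)^{\otimes5}$ are independent standard Gaussian tensors. Define $\varphi:\RR^n\to\RR^m$ by
\begin{equation}\label{eq:phi}
\varphi(x)=m^{-1/2}\big(\la G_j,x^{\otimes5}\ra\big)_{j\le m}.
\end{equation}
Write $H=n^{-1/2}\{-1,1\}^n$, which we identify with the hypercube. We call $G$ \emph{regular} if
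\begin{gather}
|\la G,v\otimes x_1\otimes\dots\otimes x_5\ra|\le C_0\sqrt m\quad\text{for all unit vectors }v,x_1,\dots,x_5,\label{eq:reg1}\\
\big||\varphi(x)|-1\big|\le\gamma^2\quad\text{and}\quad
\Big(\sum_j\big(|\varphi(x)_j|-\tfrac{2}{\gamma\sqrt m}\big)_+^2\Big)^{1/2}\le\gamma^2\quad\text{for all }x\in H.\label{eq:reg2}
\end{gather}
The last condition is only needed in Section \ref{sec:amp}.

For a suitable absolute constant $C_0$ and large $n$, the tensor $G$ is regular with probability at least $1-e^{-n}$. Since $m\ge n$, condition \eqref{eq:reg1} follows from a union bound over nets of the six spheres. For fixed $x$, the vector $\sqrt m\,\varphi(x)$ is standard Gaussian. The two quantities in \eqref{eq:reg2} are $m^{-1/2}$-Lipschitz functions of it, with means at most $\gamma^2/2$. Gaussian concentration and a union bound over $H$ give \eqref{eq:reg2} when $\mu$ is large.

Fix a regular $G$. In this paragraph and the next, $O(\cdot)$ hides constants that do not depend on $\gamma$, $\mu$ or $n$. By \eqref{eq:reg1}, on the unit ball $\varphi$ is bounded by $C_0$ and is $5C_0$-Lipschitz. For $z=(x,v)\in\RR^n\times\RR^m$ put $q(z)=\la v,\varphi(x)\ra$, and let
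\[
p(t,z)=32t^6-48t^4|z|^2+18t^2|z|^4-|z|^6+6\gamma\cot(\pi/12)\,q(z).
\]
This is the sextic analogue of the cubics studied by Saunderson \cite{Sau}. When $|z|=1$, the first four terms form the Chebyshev polynomial $\cos(6\arccos t)$, and the last term lies in $(-1,1)$. So there are six distinct real roots, and $p$ is hyperbolic. The largest root is $\cos(\frac16\arccos s)$, where $s=-6\gamma\cot(\pi/12)q(z)$.

Put $N=\lambda_{\max}/\cos(\pi/12)$. This function is convex, even and positive away from the origin, so it is a norm, and $K_p$ is a multiple of its unit ball. Taylor expansion at $s=0$ gives
\begin{equation}\label{eq:N}
N(z)=1-\gamma\la v,\varphi(x)\ra+O(\gamma^2|v|^2)\qquad\text{for }z=(x,v),\ |z|=1.
\end{equation}

\paragraph{Slack matrix} For $x,y\in H$ let
\[
z_x=\big(x,\tfrac\gamma2\varphi(x)\big),\qquad g_y=\big(y,-\tfrac\gamma2\varphi(y)\big).
\]
We claim that
\begin{equation}\label{eq:bounds}
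N(z_x)\le1-\tfrac38\gamma^2+O(\gamma^3),\qquad N^*(g_y)\le1+\tfrac18\gamma^2+O(\gamma^3).
\end{equation}
By \eqref{eq:reg2}, $|z_x|=1+\gamma^2/8+O(\gamma^4)$. By \eqref{eq:N}, $N(z_x/|z_x|)=1-\gamma^2/2+O(\gamma^4)$. This proves the first bound.

For the second, let $z=(u,v)$ be a unit vector and put $\Delta^2=|u-y|^2+|v|^2$, so that $\la y,u\ra=1-\Delta^2/2$. The Lipschitz bound on $\varphi$ gives
\begin{align*}
\la g_y,z\ra-N(z)&\le-\tfrac12\Delta^2+\tfrac\gamma2\la\varphi(y),v\ra+\gamma\la\varphi(u)-\varphi(y),v\ra+O(\gamma^2\Delta^2)\\
&\le-\big(\tfrac12-O(\gamma)\big)\Delta^2+\tfrac\gamma2|\varphi(y)|\Delta\ \le\ \tfrac18\gamma^2+O(\gamma^3).
\end{align*}
Dividing by $N(z)=1+O(\gamma)$ proves the claim.

For small $\gamma$ we thus have $N(z_x)N^*(g_y)\le1-\gamma^2/5$. Let $\epsilon=\gamma^2/6$ and $\lambda=(1+\epsilon)(1-\gamma^2/5)$, and note that $\lambda<1$. By Lemma \ref{lem:slack}, a set between $K_p$ and $(1+\epsilon)K_p$ of semidefinite extension complexity $r$ yields a psd factorization of size $r+1$ of
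\begin{equation}\label{eq:slack}
(x,y)\mapsto\lambda-\la x,y\ra+\tfrac{\gamma^2}4\la\varphi(x),\varphi(y)\ra\qquad(x,y\in H).
\end{equation}
This matrix is nonnegative because $\varphi(x)$ is close to $\varphi(y)$ whenever $x$ is close to $y$. The next proposition says that no small factorization certifies this. We state it for products, with Section \ref{sec:amp} in mind.

\begin{proposition}\label{prop:key}
Fix integers $k,\mu\ge1$ and real numbers $a\ge0$, $b>0$ and $\lambda<(a+1)^k$. Let $\varphi_1,\dots,\varphi_k$ be independent copies of the random map \eqref{eq:phi}, and let
\[
M(x,y)=\lambda-\prod_{i=1}^k\Big(a+\la x_i,y_i\ra-b\la\varphi_i(x_i),\varphi_i(y_i)\ra\Big)\qquad(x,y\in H^k).
\]
There is a constant $C$ such that for large $n$, with probability at least $n^{-C}$, the matrix $M$ has no psd factorization of size $\lfloor\exp(n/\log^5n)\rfloor$.
\end{proposition}

Take $k=1$, $a=0$ and $b=\gamma^2/4$. Since $n^{-C}>e^{-n}$, there is a regular $G$ for which \eqref{eq:slack} has no factorization of that size. This proves Theorem \ref{thm:main} for $d=(\mu+1)n$. For other $d$, add at most $\mu$ coordinates on which $q$ does not depend. The old body is a section of the new one, and taking sections does not increase extension complexity.

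We now prove Proposition \ref{prop:key}. From here on, constants may depend on $k,\mu,a,b,\lambda$, but not on $n$.

\paragraph{A planted distribution} We first define a joint law of $(x,y,G)$ for one factor. Fix $0<\delta\le1/8$. Choose $x\in H$ uniformly, and obtain $y$ by flipping a uniformly random set of $\lfloor\delta n\rfloor$ coordinates. The law of $(x,y)$ is symmetric, and $\omega=\la x,y\ra$ is a fixed number with $\omega\ge1-2\delta\ge3/4$.

Let $\ell_1,\ell_2$ be the basis of $\mathrm{span}(x,y)$ dual to $x,y$, regarded as linear forms on $\RR^n$. Thus $\ell_1(x)=\ell_2(y)=1$ and $\ell_1(y)=\ell_2(x)=0$. Split $(\ell_1+\ell_2)^5$ into two halves:
\[
\psi_1=\ell_1^5+5\ell_1^4\ell_2+10\ell_1^3\ell_2^2,\qquad
\psi_2=\ell_2^5+5\ell_2^4\ell_1+10\ell_2^3\ell_1^2 .
\]
We identify a quintic form $\psi$ with the symmetric tensor that satisfies $\psi(u)=\la\psi,u^{\otimes5}\ra$. We have $\psi_1(x)=\psi_2(y)=1$. Moreover, $\psi_2$ vanishes to order three at $x$, and $\psi_1$ vanishes to order three at $y$. Define an operator on $(\RR^n)^{\otimes5}$ by
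\[
S=-\psi_1\psi_2^T-\psi_2\psi_1^T=\tfrac12(\psi_1-\psi_2)(\psi_1-\psi_2)^T-\tfrac12(\psi_1+\psi_2)(\psi_1+\psi_2)^T .
\]
Since $\ell_1+\ell_2=(x+y)/(1+\omega)$, we have $|\psi_1+\psi_2|^2=(2/(1+\omega))^5<2$. Hence $I+S$ is positive definite. Given $(x,y)$, draw $G_1,\dots,G_m$ independently from the centered Gaussian law with covariance $I+S$. We write $\E^*$ for expectations under this \emph{planted} law. The norms $\|\cdot\|_q$ still refer to the standard Gaussian and uniform measures.

Under the planted law, $\varphi(x)$ and $\varphi(y)$ are nearly uncorrelated. To be precise, fix $0<\rho<1$. Let $y'$ be a $\rho$-correlated copy of $y$, and let $\varphi'$ be built from a $\rho$-correlated copy of $G$, whose rows then have covariance $I+\rho^2S$. Then
\[
\E\nolimits^*\big[\la\varphi'(x),\varphi'(y')\ra\,\big|\,x,y,y'\big]=\la x,y'\ra^5-\rho^2\psi_2(y')\le1-\rho^2\psi_2(y').
\]
Also $\E^*\la x,y'\ra=\rho\omega$, and $\E^*|\psi_2(y')-1|\le C_\delta\sqrt{1-\rho}$. So if we choose $\delta$ small and then $\rho$ close to $1$, the expectation of $a+\la x,y'\ra-b\la\varphi'(x),\varphi'(y')\ra$ is at least $a+1$ minus an arbitrarily small constant.

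For general $k$, take $k$ independent copies of the planted law, and let $G$ denote the list of all $k$ tensors. Since $\lambda<(a+1)^k$, we can fix $\delta$, $\rho$ and $\eta>0$ such that for large $n$
\begin{equation}\label{eq:gap}
\E\nolimits^*\big[T_\rho^GT_\rho^yM\big]\le-\eta .
\end{equation}
The superscript shows the variable on which the noise acts.

On the other hand, low-degree polynomials cannot detect the planting when only one of the two points is given.

\begin{lemma}\label{lem:lowdeg}
There is a constant $c_0>0$ such that every polynomial $f(G)$ of degree at most $c_0n$ satisfies
\[
\big|\E\nolimits^*[f\mid x]\big|\le2^k\|f\|_2\qquad\text{and}\qquad\big|\E\nolimits^*[f\mid y]\big|\le2^k\|f\|_2 .
\]
\end{lemma}

We prove this at the end of the section.

\paragraph{Positive semidefinite factorization} Let $r=\lfloor\exp(n/\log^5n)\rfloor$, and let $\cG$ be the set of $G$ for which $M$ has a psd factorization of size $r$. Both factors may depend on $G$ in an arbitrary way. Our first step is to replace the factor indexed by $y$ with one that does not depend on $G$.

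The entry $M(x,y)$ is a polynomial of degree at most $5k$ in $y$ and $2k$ in $G$. For a suitable constant $C_1$, the number $W=n^{C_1}(1+|G|)^{2k}$ bounds the sum of the absolute values of the Fourier coefficients of $M(x,\cdot)$, for every $x$. Note that $\|W\|_8\le n^{O(1)}$. Put
\[
D=\Big\lceil\frac{n}{(\log n)^2(\log\log n)^2}\Big\rceil,\qquad s=Wr^{3/2}\epsilon_D .
\]
The factor $r^{3/2}\epsilon_D$ tends to zero faster than any power of $n$.

We claim that for every $G$ there is a function $E(G,\cdot)$ on $H^k$, \emph{the same for all $x$}, such that
\begin{equation}\label{eq:sos}
T_\rho^yM(x,\cdot)+E(G,\cdot)\ \text{ is a $2D$-square for every }x\in H^k,
\end{equation}
with $\|E(G,\cdot)\|_2\le s$ if $G\in\cG$, and $E(G,\cdot)=W$ otherwise.

For $G\notin\cG$ this is clear, since $1\pm\chi=\frac12(1\pm\chi)^2$ for every character $\chi$. For $G\in\cG$, take a factorization $M=\Tr(A(y)B(x))$ satisfying \eqref{eq:normal}. By Lemma \ref{lem:noise}(a), $T_\rho A=\Sigma+e$, where $\Sigma$ is a $D$-square and $\|e\|_4\le s/r$. Replace $e(y)$ by its orthogonal projection onto the span of the matrices $B(x)$. This does not increase $|e(y)|$, and it does not change the functions
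\[
h_x(y):=\Tr(e(y)B(x))=T^y_\rho M(x,y)-\Tr(\Sigma(y)B(x)).
\]
Every $h_x$ has degree at most $2D$, so the projected $e$ also has degree at most $2D$. Let $E=s/2+r^2|e|^2/(2s)$. Then $\|E(G,\cdot)\|_2\le s$, and
\[
T^y_\rho M(x,\cdot)+E=\Tr(\Sigma B(x))+\frac{(h_x+s)^2}{2s}+\frac{r^2|e|^2-h_x^2}{2s}.
\]
Since $|B(x)|\le r$, the last numerator is a positive semidefinite quadratic form in the entries of $e$. This proves \eqref{eq:sos}.

Let $\chi(y)$ be the vector of all characters of degree at most $2D$ on $H^k$. Its length $r_1$ satisfies $\log r_1=O(D\log(n/D))=o(n/\log^2n)$. By \eqref{eq:sos} there are matrices $Q_x(G)\in\S_+^{r_1}$ with
\begin{equation}\label{eq:gram}
T_\rho^yM(x,y)+E(G,y)=\chi(y)^TQ_x(G)\chi(y).
\end{equation}
Averaging over $y$ gives $\Tr Q_x(G)\le2W$. All the conditions on $E$ and $Q_x$ are semialgebraic, so we may choose them to be measurable functions of $G$.

Our second step is to apply noise to $G$. Use Lemma \ref{lem:noise}(b) with degree $D'=\lfloor c_0n/4\rfloor$. For each $x$ it gives $\mathcal RQ_x=\Sigma_x+e_x$, where $\Sigma_x(G)$ is positive semidefinite for every $G$, the error $e_x$ has degree at most $2D'$, and $\|e_x\|_4\le n^{O(1)}\sqrt{r_1}\,\epsilon_{D'}$. Apply $\mathcal R$ to both sides of \eqref{eq:gram}. Since $M$ has degree $2k$ in $G$, we obtain, for all $x$, $y$ and $G$,
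\begin{equation}\label{eq:pointwise}
T_\rho^GT_\rho^yM+\mathcal RE(G,y)\ge-r_1|e_x(G)| .
\end{equation}

Now take the planted expectation of \eqref{eq:pointwise}. Each of the two error terms involves only one of the points $x,y$, so Lemma \ref{lem:lowdeg} applies to it. The polynomial $|e_x|^2$ has degree at most $c_0n$, and therefore
\[
r_1\E\nolimits^*|e_x(G)|\le r_1\max_x\big(2^k\|e_x\|_4^2\big)^{1/2}\le n^{O(1)}r_1^{3/2}\epsilon_{D'}=o(1).
\]
The point $y$ is uniform and $\mathcal R$ is a contraction of $L^2$, so
\[
\E\nolimits^*[\mathcal RE]\le2^k\|E\|_2\le o(1)+2^k\|W\|_4\Pr[G\notin\cG]^{1/4}.
\]
Here $\|E\|_2$ is taken over both $G$ and $y$, and the probability refers to the standard Gaussian law. Together with \eqref{eq:gap}, these estimates give $\eta-o(1)\le n^{O(1)}\Pr[G\notin\cG]^{1/4}$. This proves Proposition \ref{prop:key}.

\begin{proof}[Proof of Lemma \ref{lem:lowdeg}]
By symmetry it is enough to condition on $x$. Let $(h_\alpha)$ be the orthonormal Hermite basis. We show that for $k=1$
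\begin{equation}\label{eq:ld}
\sum_{|\alpha|\le c_0n}\E\nolimits^*[h_\alpha\mid x]^2\le2 .
\end{equation}
For $k$ independent copies the corresponding sum is at most $2^k$, and the lemma follows from the Cauchy--Schwarz inequality.

We use the usual second-moment calculation for spiked covariances (compare \cite{BKW}). Let $\E_S$ denote expectation when the $m$ rows have covariance $I+S$. Then $\E_Sh_\alpha=0$ for odd $|\alpha|$, and
\begin{equation}\label{eq:det}
\sum_{|\alpha|=2j}\E\nolimits_Sh_\alpha\,\E\nolimits_{S'}h_\alpha=[t^j]\det(I-tSS')^{-m/2}.
\end{equation}
Indeed, both sides are polynomials that are homogeneous of degree $j$ in each of $S$ and $S'$. For small $S,S'$, the sum over $j$ of either side is the inner product of the two likelihood ratios.

Given $x$, let $y,\tilde y$ be two independent samples, with associated operators $S,\tilde S$ and forms $\psi_i,\tilde\psi_i$. Write $y=\omega x+\sqrt{1-\omega^2}\,w$, define $\tilde w$ in the same way, and put $\zeta=\la w,\tilde w\ra$. If $F,\tilde F$ are the two flipped sets, then
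\[
\zeta=\frac{4\,(|F\cap\tilde F|-\E|F\cap\tilde F|)}{n(1-\omega^2)} .
\]
By Hoeffding's inequality for sampling without replacement, $\E|\zeta|^i\le(Ci/n)^{i/2}$ for all $i\ge1$.

The form $\ell_2$ is a multiple of $w$. Hence $\psi_1$ and $\psi_2$ are combinations, with bounded coefficients, of the symmetric products $w^ix^{5-i}$, and only $i\ge3$ occurs in $\psi_2$. The inner product of $w^ix^{5-i}$ with $\tilde w^{i'}x^{5-i'}$ is $\zeta^i/\binom5i$ if $i=i'$, and zero otherwise. So the $2\times2$ matrix $\Gamma_{ij}=\la\psi_i,\tilde\psi_j\ra$ has $\Gamma_{11}=O(1)$, and its other three entries are $O(|\zeta|^3)$.

The nonzero eigenvalues of $S\tilde S$ are those of $J\Gamma J\Gamma^T$, where $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. This matrix has trace $2(\Gamma_{11}\Gamma_{22}+\Gamma_{12}\Gamma_{21})=O(|\zeta|^3)$ and determinant $(\det\Gamma)^2=O(\zeta^6)$. Both eigenvalues therefore have modulus at most $C|\zeta|^3$. For $1\le j\le n$, the expectation of \eqref{eq:det} over $y,\tilde y$ is then at most
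\[
\binom{m+j-1}{j}C^j\E|\zeta|^{3j}\le\Big(C'\cdot\frac nj\cdot\Big(\frac jn\Big)^{3/2}\Big)^j=\big(C'\sqrt{j/n}\big)^j .
\]
This is at most $2^{-j}$ for $j\le c_0n$ if $c_0$ is small. Summing over $j$ gives \eqref{eq:ld}.
\end{proof}

\begin{remark}[High probability]\label{rem:whp}
The regular tensors for which we proved the lower bound form a set of measure at least $n^{-C}/2$. By Gaussian isoperimetry, with probability $1-o(1)$ a random $G$ is regular and lies within distance $\log n$ of this set. Such a perturbation changes $\varphi$ by at most $m^{-1/2}\log n$ on the unit ball, and so changes $K_p$ by a factor $1+o(1)$. Thus Theorem \ref{thm:main}, with $\epsilon/2$ in place of $\epsilon$, holds for a random $G$ with probability $1-o(1)$.
\end{remark}

\begin{remark}[Convex forms]\label{rem:convex}
By \eqref{eq:reg1}, the form $f(z)=|z|^6-6\gamma q(z)$ is convex when $\gamma$ is small. The norm $f^{1/6}$ satisfies \eqref{eq:N}, which is the only property of $N$ that we used. So the same lower bound holds for $\{f\le1\}$.
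\end{remark}

\section{Proof of Theorem \ref{thm:amp}}\label{sec:amp}

The plan is to compose $k$ norms of the above type so that their gaps multiply. For this they must first be made monotone.

\paragraph{A monotone norm} Fix a regular $G$ and let $\nu=n+m$. For $s=(s_1,s_2)\in\RR^{2\nu}$ put
\[
N_1(s)=\Big(\Big|\frac{s_1+s_2}{\sqrt2}\Big|^2+N\Big(\frac{s_1-s_2}{\sqrt2}\Big)^2\Big)^{1/2}.
\]
The dual norm $N_1^*$ is given by the same formula with $N^*$ in place of $N$. Both are within a factor two of the Euclidean norm. Let $s^{\rm abs}$ be the vector of absolute values of the entries of $s$, and define
\[
N_2(s)=\min\{N_1(s'):s'\ge s^{\rm abs}\text{ entrywise}\}.
\]
This is a norm that is nondecreasing in the absolute value of each entry. It satisfies $N_2(s)\le N_1(s^{\rm abs})$. It also satisfies $N_2^*(g)\le N_1^*(g^{\rm abs})$, because $\la g,s\ra\le\la g^{\rm abs},s'\ra$ whenever $s'\ge s^{\rm abs}$. Its epigraph is described by $O(\nu)$ linear inequalities, one second-order cone and one copy of $\Lambda_p$.

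Let $e\in\RR^\nu$ have $n$ entries equal to $n^{-1/2}$, followed by $m$ entries equal to $m^{-1/2}$, so that $|e|^2=2$. For $z\in\RR^\nu$ put $\hat z=(e+z,e-z)/\sqrt2$. Then
\[
\la\hat g_y,\hat z_x\ra=2+\la x,y\ra-\tfrac{\gamma^2}{4}\la\varphi(x),\varphi(y)\ra .
\]
By the second condition in \eqref{eq:reg2}, the negative parts of $\hat z_x$ and $\hat g_y$ have Euclidean norm at most $\gamma^3$. Taking absolute values therefore changes $N_1(\hat z_x)$ and $N_1^*(\hat g_y)$ by $O(\gamma^3)$. With \eqref{eq:bounds} we get, for small $\gamma$,
\begin{equation}\label{eq:mono}
N_2(\hat z_x)N_2^*(\hat g_y)\le2+\tfrac12\big(N(z_x)^2+N^*(g_y)^2\big)+O(\gamma^3)\le3-\tfrac{\gamma^2}5 .
\end{equation}

\paragraph{Composition} Choose $k$ such that $\lambda:=R(3-\gamma^2/5)^k<3^k$. Apply Proposition \ref{prop:key} with $a=2$ and $b=\gamma^2/4$. Since $n^{-C}>ke^{-n}$, there are $k$ regular tensors for which the matrix $M$ has no psd factorization of size $\lfloor\exp(n/\log^5n)\rfloor$. Let $N_2^{(1)},\dots,N_2^{(k)}$ be the corresponding monotone norms.

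Define a norm $\Phi_i$ on $(\RR^{2\nu})^{\otimes i}$ by $\Phi_1=N_2^{(1)}$ and
\[
\Phi_i(Z)=N_2^{(i)}\big(\Phi_{i-1}(Z_1),\dots,\Phi_{i-1}(Z_{2\nu})\big),
\]
where $Z_1,\dots,Z_{2\nu}$ are the slices of $Z$ in the last index. Let $K$ be the unit ball of $\Phi_k$, in dimension $d=(2\nu)^k$. By monotonicity, $K$ is described by one epigraph constraint for each internal node of a $2\nu$-ary tree of depth $k$. This uses $O(d)$ variables, which proves (i).

Induction on $k$ gives
\[
\Phi_k(s_1\otimes\dots\otimes s_k)=\prod_iN_2^{(i)}(s_i),\qquad
\Phi_k^*(g_1\otimes\dots\otimes g_k)\le\prod_i(N_2^{(i)})^*(g_i).
\]
Suppose that $K\subset L\subset RK$ and that $L$ has semidefinite extension complexity $r$. By \eqref{eq:mono}, Lemma \ref{lem:slack} applies to the vectors $\bigotimes_i\hat z_{x_i}$ and $\bigotimes_i\hat g_{y_i}$. The resulting matrix is exactly $M$. Hence $r+1>\lfloor\exp(n/\log^5n)\rfloor$, and so $r\ge\exp(d^{1/(2k)})$ for large $n$. This proves (ii).

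\section{Proof of Lemma \ref{lem:noise}}\label{sec:noise}

We work in Gaussian space and pass to the hypercube at the end. Let $\cN$ be the operator that multiplies the Hermite component $u^{=j}$ of degree $j$ by $j$, and let $u^{>J}=\sum_{j>J}u^{=j}$. Write $U_t=T_{e^{-t}}=e^{-t\cN}$.

\paragraph{Extracting squares} The next lemma follows the argument of Kothari and Lin \cite[Section 3.1]{KL}. The recursion on the remainders and the choice of thresholds are theirs. Below, $g$ takes values in the Hilbert--Schmidt operators from $\RR^r$ to a Hilbert space. A sum or average of functions of the form $g^Tg$ has the same form, by stacking the factors.

\begin{lemma}\label{lem:extract}
Let $t>0$, $\theta=(1+e^t)/2$ and $b_l=8l^22^l$. For every integer $L\ge1$ and every $A:\RR^N\to\S^r_+$ in $L^2$, we can write $U_tA=g^Tg+Z$ with $Z\succeq0$ and
\[
\|Z\|_2\le e^{-2^L/10}\|A\|_2,\qquad\sum_j\theta^j\|g^{=j}\|_2^2\le4\sqrt r\,2^{b_L}\|A\|_2 .
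\]
\end{lemma}

\begin{proof}
We use the following fact twice. Let $u$ be a function of $\sum_j\sigma_j\xi_j$, where the $\xi_j$ are independent standard Gaussian vectors, and let $\cN_j$ be the degree operator in $\xi_j$. Then for $w_j\ge0$,
\begin{equation}\label{eq:star}
\sum_jw_j\sigma_j^2\le\sum_j\sigma_j^2\quad\Longrightarrow\quad\Big\la u,\prod_jw_j^{\cN_j}u\Big\ra\le\|u\|_2^2 .
\end{equation}
Indeed, by the addition formula for Hermite polynomials, this inner product equals $\sum_i\bar w^i\|u^{=i}\|_2^2$, where $\bar w=\sum w_j\sigma_j^2/\sum\sigma_j^2$.

\emph{One round.} Let $\tau=t/2^{L+1}$ and $t_l=2^l\tau$, so that $t_L=t/2$. Let $F\succeq0$ be in $L^2$ and put $h=F^{1/2}$. For $0\le l\le L$ define
\[
h_l(y,\xi_0,\dots,\xi_l)=h\Big(e^{-t_l}y+\sum_{j\le l}\sigma_j\xi_j\Big),\qquad
\sigma_0^2=1-e^{-2t_0},\quad\sigma_j^2=e^{-2t_{j-1}}-e^{-2t_j}.
\]
Thus $h_l$ is obtained from $h_{l-1}$ by applying further noise $\xi_l$, of duration $t_{l-1}$, to $y$. Let $X_l=\cN_0+\dots+\cN_l$. Let $P_l$ be the orthogonal projection, acting on the variables $\xi$, onto the subspace where $X_j\le b_j$ for all $j\le l$, and put $P_{-1}=I$. Write $[u]=\E_\xi u^Tu$, which is a positive semidefinite function of $y$, and set
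\[
F_l=[(P_{l-1}-P_l)h_l],\qquad V_l=[P_lh_l].
\]
By orthogonality, $U_{t_0}F=F_0+V_0$ and $U_{t_{l-1}}V_{l-1}=F_l+V_l$. Hence for $s\ge t_L$,
\begin{equation}\label{eq:round}
U_sF=U_{s-t_L}V_L+\sum_{l=0}^LU_{s-t_l}F_l .
\end{equation}

We first show that $\|F_l\|_2\le a_l\|F\|_2$, where $a_0=2^{-1/2}$ and $a_l=\exp(-2^{l+1})$ for $l\ge1$. Since $b_0=0$, we have $F_0(y)=\frac12\E(h(y')-h(y''))^2$, where $y',y''$ are independent noisy copies of $y$. Positive semidefinite matrices $X,Y$ satisfy $|(X-Y)^2|\le|X^2-Y^2|$, as one sees by comparing diagonal entries in an eigenbasis of $X-Y$. Therefore
\[
|F_0(y)|^2\le\tfrac14\E|F(y')-F(y'')|^2\le\tfrac12U_\tau(|F|^2)(y),
\]
which is the bound for $l=0$.

For $l\ge1$, let $\kappa=1/(2l)$. On the range of $P_{l-1}-P_l$ we have $X_{l-1}\le b_{l-1}$ and $X_l>b_l$. There the operator $(1-\kappa)^{X_{l-1}}(1+\kappa)^{\cN_l}$ is at least
\[
(1-\kappa)^{b_{l-1}}(1+\kappa)^{b_l-b_{l-1}}\ge\exp\big(\kappa(b_l-2b_{l-1})-\kappa^2b_l\big)\ge\exp(2^{l+1}).
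\]
Since $\sigma_l^2\le\sum_{j<l}\sigma_j^2$, we may apply \eqref{eq:star} to this operator and to $h_l(y,\cdot)v$, for fixed $y$ and any $v\in\RR^r$. This gives $F_l\preceq a_lU_{t_l}F$, and the bound follows.

Next consider the first term of \eqref{eq:round}. Let $\tilde h(y,\xi',\xi)$ be $h_L$ with further noise $\xi'$, of duration $s-t_L$, applied to $y$. Then $U_{s-t_L}V_L=g^Tg$, where $g(y)=P_L\tilde h(y,\cdot,\cdot)$. We have $P_L\preceq2^{b_L}2^{-X_L}$, and $P_L$ commutes with the degree operator in $y$. Apply \eqref{eq:star} with weight $\theta$ on $y$, weight $1$ on $\xi'$, and weight $1/2$ on $\xi$. This is allowed because $\theta e^{-t}+\frac12(1-e^{-t})=1$. We obtain
\begin{equation}\label{eq:survive}
\sum_j\theta^j\|g^{=j}\|_2^2\le2^{b_L}\E\Tr F\le2^{b_L}\sqrt r\,\|F\|_2 .
\end{equation}

\emph{Recursion.} We claim that for every nonnegative multiple $s$ of $\tau$ and every $F\succeq0$, we can write $U_sF=g^Tg+Z$ with $Z\succeq0$ and
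\[
\|Z\|_2\le e^{(t/2-s)/(10\tau)}\|F\|_2,\qquad\sum_j\theta^j\|g^{=j}\|_2^2\le4\sqrt r\,2^{b_L}\|F\|_2 .
\]
For $s\le t/2$ take $g=0$. For larger $s$, use \eqref{eq:round} and \eqref{eq:survive}, and apply the induction hypothesis to each $U_{s-t_l}F_l$. Both bounds are preserved, because $\sum_la_le^{2^l/10}<1$ and $\sum_la_l\le3/4$. The case $s=t$ is the lemma.
\end{proof}

\paragraph{A bounded cut-off} Sharp truncation of the Hermite expansion is too large on $L^q$ for our purposes. We construct a milder truncation by analytic continuation of the semigroup, in the spirit of Pisier \cite{Pis}.

\begin{lemma}\label{lem:cutoff}
For every $\beta>0$ there is an integer $d_0$ such that, for all large $J$, some real sequence $\phi$ satisfies $\phi(j)=1$ for $j\le J$ and $\phi(j)=0$ for $j>d_0J$, and $\phi(\cN)$ has norm at most $e^{\beta J}$ on Hilbert-space-valued $L^q$, for all $2\le q\le16$.
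\end{lemma}

\begin{proof}
A real operator on $L^q$ extends to Hilbert-space-valued functions with the same norm, so it is enough to treat scalar functions. The operator $e^{-\zeta\cN}$ is a contraction of $L^\infty$ for $\zeta\ge0$, and of $L^2$ for $\operatorname{Re}\zeta\ge0$. By Stein interpolation \cite[Chapter III]{Ste}, it is a contraction of $L^q$ for $|\arg\zeta|\le\pi/q$. Hence, for $2\le q\le16$, the operator $z^{\cN}$ is a contraction for all $z$ in
\[
\Omega=\{0\}\cup\{e^{-\zeta}:|\arg\zeta|<\pi/16\},
\]
which is a complex neighborhood of $[0,1)$.

By Chebyshev's inequality for polynomials, we can fix $\rho_0<1$ such that $|u(1/\rho_0)|\le e^{\beta J/2}\max_{[0,1]}|u|$ for all $J$ and all real polynomials $u$ of degree at most $J$. By the Hahn--Banach theorem there is a signed measure $\sigma$ on $[0,1]$, of total variation at most $e^{\beta J/2}$, with $\int s^j\,d\sigma=\rho_0^{-j}$ for $j\le J$.

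There is also a polynomial $\pi$ that maps the closed unit disc into $\Omega$ and has $\pi(0)=0$ and $\pi(1)=\rho_0$. To get one, take a Riemann map fixing $0$ from the disc onto a convex neighborhood of $[0,\rho_0]$ inside $\Omega$, and rescale its argument so that $1$ goes to $\rho_0$. Then take a Taylor polynomial of high degree and add a small linear correction. Let $d_0=\deg\pi$ and
\[
\alpha(j)=\sum_{i\le d_0J}[w^i]\,\pi(w)^j .
\]
Then $\alpha(j)=\rho_0^j$ for $j\le J$, and $\alpha(j)=0$ for $j>d_0J$. Cauchy's formula for $w\mapsto\pi(w)^{\cN}$ on the unit circle shows that $\alpha(\cN)$ has norm at most $d_0J+1$. The sequence $\phi(j)=\operatorname{Re}\alpha(j)\int s^j\,d\sigma$ has the required properties.
\end{proof}

\paragraph{Conclusion} Let $e^{-t}=\rho$, and assume that $\|A\|_8=1$. Take $\beta=(\log\theta)/60\le t/60$ and $J=\lfloor D/d_0\rfloor$. Let $\Pi=\phi(\cN)$ be the cut-off of Lemma \ref{lem:cutoff}, and put $\mathcal R=\Pi U_t$. Since $|\phi(j)|\le e^{\beta J}\le e^{tj}$ for $j>J$, this is a contraction of $L^2$. It takes values in degree at most $D$, and it equals $T_\rho$ in degree at most $J$. For $q\in\{4,8\}$, H\"older's inequality between $L^2$ and $L^{2q}$ gives
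\begin{equation}\label{eq:holder}
\|u-\Pi u\|_q\le2e^{\beta J}\,\|u^{>J}\|_2^{1/(q-1)}\,\|u\|_{2q}^{(q-2)/(q-1)} .
\end{equation}

Apply Lemma \ref{lem:extract} with the largest $L$ such that $2^{b_L}\le\theta^{J/2}$. Then $2^L=\Omega(D/\log^2D)$ and $\|g^{>J}\|_2\le2r^{1/4}\theta^{-J/4}$. Both $g^Tg$ and $Z$ lie between $0$ and $U_tA$, so $\|g\|_{16}\le r^{1/4}$ and $\|Z\|_8\le1$. By \eqref{eq:holder} and H\"older's inequality, for large $D$,
\[
\|g-\Pi g\|_8\le r^{1/4}\theta^{-J/60},\qquad\|Z\|_4\le e^{-2^L/30},\qquad\|U_tA-\mathcal RA\|_4\le2e^{\beta J-tJ/3}.
\]
The function $\Sigma=(\Pi g)^T(\Pi g)$ is a $D$-square, and $\|g^Tg-\Sigma\|_4\le3\sqrt r\,\theta^{-J/60}$. Thus, for a suitable $c$, both $U_tA$ and $\mathcal RA$ are within $\sqrt r\,\epsilon_D$ of $\Sigma$ in $L^4$. This proves (b).

For (a), choose $t$ with $\frac2\pi\arcsin e^{-t}=\rho$, and apply the above to the function $u\mapsto A(\sign u)$. Then take the conditional expectation given $\sign u=y$. This turns $U_t(A\circ\sign)$ into $T_\rho A(y)$. It turns $\Sigma$ into an average of $D$-squares in $y$, which is again a $D$-square. Conditional expectation does not increase the $L^4$ error, so (a) follows. \qed

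\begin{thebibliography}{99}
\small

\bibitem{AP} A.~A. Ahmadi and P.~A. Parrilo. A convex polynomial that is not sos-convex. \emph{Math. Program.} 135 (2012).

\bibitem{BKW} A.~S. Bandeira, D.~Kunisky and A.~S. Wein. Computational hardness of certifying bounds on constrained PCA problems. \emph{ITCS} 2020.

\bibitem{BHK} B.~Barak, S.~B. Hopkins, J.~Kelner, P.~K. Kothari, A.~Moitra and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.} 48 (2019).

\bibitem{BTN} A.~Ben-Tal and A.~Nemirovski. On polyhedral approximations of the second-order cone. \emph{Math. Oper. Res.} 26 (2001).

\bibitem{BDP} J.~Bri\"et, D.~Dadush and S.~Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.} 153 (2015).

\bibitem{BCR} J.~Brown-Cohen and P.~Raghavendra. Extended formulation lower bounds for refuting random CSPs. arXiv:1911.02911, 2019.

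\bibitem{Faw} H.~Fawzi. On polyhedral approximations of the positive semidefinite cone. arXiv:1811.09649, 2018.

\bibitem{FGPRT} H.~Fawzi, J.~Gouveia, P.~A. Parrilo, R.~Z. Robinson and R.~R. Thomas. Positive semidefinite rank. \emph{Math. Program.} 153 (2015).

\bibitem{FSP} H.~Fawzi, J.~Saunderson and P.~A. Parrilo. Semidefinite approximations of the matrix logarithm. \emph{Found. Comput. Math.} 19 (2019).

\bibitem{Gar} L.~G\r{a}rding. An inequality for hyperbolic polynomials. \emph{J. Math. Mech.} 8 (1959).

\bibitem{GPT} J.~Gouveia, P.~A. Parrilo and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38 (2013).

\bibitem{Gul} O.~G\"uler. Hyperbolic polynomials and interior point methods for convex programming. \emph{Math. Oper. Res.} 22 (1997).

\bibitem{HN} J.~W. Helton and J.~Nie. Semidefinite representation of convex sets. \emph{Math. Program.} 122 (2010).

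\bibitem{HKP} S.~B. Hopkins, P.~K. Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and D.~Steurer. The power of sum-of-squares for detecting hidden structures. \emph{FOCS} 2017.

\bibitem{KL} P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem{LRS} J.~R. Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC} 2015.

\bibitem{NS} T.~Netzer and R.~Sanyal. Smooth hyperbolicity cones are spectrahedral shadows. \emph{Math. Program.} 153 (2015).

\bibitem{Oli} R.~Oliveira. Conditional lower bounds on the spectrahedral representation of explicit hyperbolicity cones. \emph{ISSAC} 2020.

\bibitem{OAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, github.com/openai/math, October 2026.

\bibitem{Pis} G.~Pisier. Holomorphic semi-groups and the geometry of Banach spaces. \emph{Ann. of Math.} 115 (1982).

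\bibitem{RRSW} P.~Raghavendra, N.~Ryder, N.~Srivastava and B.~Weitz. Exponential lower bounds on spectrahedral representations of hyperbolicity cones. \emph{SODA} 2019.

\bibitem{Ren} J.~Renegar. Hyperbolic programs, and their derivative relaxations. \emph{Found. Comput. Math.} 6 (2006).

\bibitem{Sau} J.~Saunderson. Certifying polynomial nonnegativity via hyperbolic optimization. \emph{SIAM J. Appl. Algebra Geom.} 3 (2019).

\bibitem{Ste} E.~M. Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
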